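\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{TheoremA}{Theorem A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{cit}[theorem]{Citation}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ad}{\mathbb A}
\newcommand{\OS}{\mathcal O_S}
\newcommand{\Ch}{\mathcal X}
\newcommand{\Ball}{\mathbb B}
\newcommand{\Sph}{\mathbb S}
\newcommand{\rH}{\widetilde{\mathrm H}}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\title[Finiteness properties of parabolic arithmetic groups]{Finiteness properties of parabolic arithmetic groups over global function fields}
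\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a parabolic subgroup of an isotropic semisimple group over a global function field. We determine the finiteness length of the $S$-arithmetic subgroups of $P$. The formula contains Bux's theorem on Borel subgroups and the Rank Theorem of Bux, K\"ohl and Witzel as its two extreme cases. For split groups we also compute all geometric invariants $\Sigma^m(P(\OS))$. As applications we obtain the finiteness lengths of Abels' groups over $\OS$ and a proof of Witzel's conjecture on Borel groups over $\Z[1/N]$.
\end{abstract}

\maketitle

\noindent
Arithmetic groups over function fields tend to lose their finiteness properties in a definite dimension. The first series of examples is due to U.~Stuhler \cite{Stuhler}: if $\OS$ is the ring of functions on a curve over a finite field that are regular outside a finite set $S$ of places, then $\mathrm{SL}_2(\OS)$ is of type $\mathrm F_{|S|-1}$ and not of type $\mathrm{FP}_{|S|}$. Here \emph{type $\mathrm F_m$} asks for a classifying space with finitely many cells up to dimension $m$, and the weaker \emph{type $\mathrm{FP}_m$} asks for the analogous finiteness of a projective resolution of $\Z$. The \emph{finiteness length} of a group is the supremum of those $m$ for which it is of type $\mathrm F_m$.

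Let $G$ be a semisimple group over a global function field $K$, and let $P$ be a parabolic $K$-subgroup. The finiteness length of $P(\OS)$ is known when $P$ is very large or very small.

\begin{description}
\item[$P=G$] For $G$ isotropic and absolutely almost simple, the finiteness length is $\sum_{v\in S}\rk_{K_v}G-1$. This is the Rank Theorem of Bux, K\"ohl and Witzel \cite{BKW}. The upper bound is due to Bux and Wortman \cite{BW07}.
\item[$P$ a Borel subgroup of a Chevalley group] The finiteness length is $|S|-1$, by Bux \cite[Theorem~A]{Bux}. Using work of Bestvina, Eskin and Wortman \cite{BEW} and of Gandini \cite{Gandini}, Santos Rego \cite{SR2} extended this to the soluble groups generated by a split maximal torus and the unipotent radical of a proper parabolic subgroup.
\item[The groups in between] For split $G$, Santos Rego characterized finite presentability under mild restrictions \cite{SR1}. He also obtained the upper bound $|S|-1$ for certain $P$, and he records the computation of the finiteness length as an open problem \cite[Section~1.1]{SR2}.
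\end{description}

We solve this problem, for split and non-split groups alike. Let $\Delta$ be the set of simple roots of $G$ relative to $K$, and let $I\subseteq\Delta$ be the set of simple roots of a Levi factor of $P$. A \emph{block} of $P$ is a subset $J\subseteq\Delta$ that is either a connected component of $I$ or consists of a single root orthogonal to all of $I$. For any $J\subseteq \Delta$, let $G_J$ be the product of the $K$-isotropic almost $K$-simple factors of the standard Levi subgroup with simple roots $J$. Put
\[
 d(J):=\sum_{v\in S}\rk_{K_v}G_J,\qquad d:=\min\{d(J)\mid J\text{ is a block of }P\}.
\]

\begin{TheoremA}
Let $G$ be a connected semisimple isotropic group over a global function field $K$, let $P\le G$ be any parabolic $K$-subgroup, and let $S$ be a finite non-empty set of places. Then every $S$-arithmetic subgroup of $P$ is of type $\mathrm F_{d-1}$ and not of type $\mathrm{FP}_d$.
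\end{TheoremA}

For split groups $d(J)=|S|\,|J|$. Thus $I=\emptyset$ gives Bux's theorem. For arbitrary $G$, the case $I=\Delta$ gives the Rank Theorem. Neither result is used in the proof. As a further example, let $P\le\mathrm{SL}_n$ consist of the block triangular matrices with diagonal blocks of sizes $n_1,\dots,n_k$. If two consecutive sizes equal $1$, the finiteness length is $|S|-1$. Otherwise it is
\[
 |S|\cdot\min\{n_i-1\mid n_i\ge2\}-1 .
\]

The same proof computes geometric invariants (Theorem~\ref{thm:sigma}). For Borel subgroups, \cite[Section~8]{Bux} gives an upper and a lower bound for these invariants and shows that neither is sharp in higher rank. Corollary~\ref{cor:borel} gives the exact answer. Over $\Z[1/N]$, the corresponding answer was conjectured by Witzel and proved by Schesler \cite{Schesler} for classical groups and sufficiently large primes. Corollary~\ref{cor:witzel} removes both restrictions.

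Sections~\ref{sec:roots} and~\ref{sec:buildings} set up notation. In Section~\ref{sec:generic} we determine which skeleta of a Bruhat--Tits building can be moved downhill with respect to a linear height. We work in the building at infinity, where general position is always available, and so the residue fields play no role. Section~\ref{sec:descent} patches such moves together. Section~\ref{sec:reduction} constructs a height function from reduction theory, and Section~\ref{sec:proof} shows that it is almost linear on large balls and deduces Theorem~A. The geometric invariants are treated in Section~\ref{sec:sigma}.

Several ideas are borrowed. Filling spheres at infinity inside a union of apartments with a common chamber is the method used by Young \cite{Young} and by Leuzinger and Young \cite{LY} for horospheres, whose connectivity had been found in \cite{BW11}. Proposition~\ref{prop:spheres} follows Schesler \cite{Schesler}. Section~\ref{sec:descent} adapts the pushing arguments of Renz \cite{Renz} and of Bieri and Geoghegan \cite{BG}. Our height function is a coarse relative of the one in \cite{BKW}, and transporting a local sphere into a cocompact subspace appears in Wortman's paper \cite{Wortman}.

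\section{Preliminaries on roots and parabolic subgroups}\label{sec:roots}

We use \cite{BT} for the structure of reductive groups. For a group $Q$ over a field $k$, let $\Ch_k(Q)$ be its group of $k$-characters tensored with $\R$. We keep $K$, $S$, $G$ and $P$ as in Theorem~A and fix the following data.
\begin{itemize}
\item $\Gamma\le P(K)$ is an $S$-arithmetic subgroup.
\item $P_0=M_0U_0\le P$ is a minimal parabolic $K$-subgroup. Here $U_0$ is the unipotent radical and $M_0$ is the centralizer of a maximal $K$-split torus $A$.
\item $E:=\Ch_K(A)=\Ch_K(P_0)$ carries an inner product invariant under the Weyl group. The simple roots form a basis $\Delta$ with dual basis $(\varpi_\alpha)_{\alpha\in\Delta}$.
\item $L_J\ge M_0$ is the standard Levi subgroup with simple roots $J\subseteq\Delta$. Thus $P=L_IU_P$, where $U_P$ is the unipotent radical, and $\Ch_K(P)=I^\perp\subseteq E$.
\item $\Lambda:=\{\lambda\in E\mid\langle\lambda,\alpha\rangle\ge0\text{ for all }\alpha\in I\}$.
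\item For $v\in S$, the torus $A_v\ge A$ is maximal $K_v$-split, and $B_v$ is a minimal parabolic $K_v$-subgroup with $A_v\le B_v\le P_0$. Its unipotent radical is $U_v$ and its set of simple roots is $\Pi_v$.
\item $V$ is the real vector space with dual $V^*=\bigoplus_{v\in S}\Ch_{K_v}(A_v)=\bigoplus_{v\in S}\Ch_{K_v}(B_v)$. The disjoint union $\Pi$ of the $\Pi_v$ is a basis of $V^*$.
\item $\iota\colon E\to V^*$ restricts a character of $P_0$ to each $B_v$.
\end{itemize}
Restriction from $A_v$ to $A$ maps $\Pi_v$ into $\Delta\cup\{0\}$, and it maps the $v$-component of $\iota\lambda$ back to $\lambda$.

\begin{Def}
Let $\theta=\sum_{a\in\Pi}\theta_aa\in V^*$. If all $\theta_a\ge0$, the \emph{depth} of $\theta$ is the cardinality of its support $\{a\mid\theta_a\neq0\}$. Otherwise $\dep\theta:=\infty$.
\end{Def}

For $J\subseteq\Delta$, the set $\{a\in\Pi\mid a|_A\in J\cup\{0\}\}$ is the union of the Dynkin diagrams of $L_J$ over the fields $K_v$. Let $\Pi(J)$ be the union of those of its connected components that contain a root non-trivial on $A$. The torus $A$ centralizes the $K$-anisotropic almost $K$-simple factors of $L_J$. It acts non-trivially on every absolutely simple factor of a $K$-isotropic one, since these are conjugate under the Galois group. Hence $\Pi(J)$ is the union of the Dynkin diagrams of $G_J$ over the $K_v$. We obtain
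\[
 d(J)=|\Pi(J)|,\qquad \Pi(J)=\bigcup_{\alpha\in J}\Pi(\{\alpha\}).
\]
For the second equation, follow a path in $\Pi(J)$ until it first meets a root that is non-trivial on $A$.

\begin{lemma}\label{lem:support}
For $\lambda\in E$, the form $\iota\lambda$ has finite depth if and only if $\lambda$ is a non-negative combination of $\Delta$. If such a $\lambda$ has support $J$, then $\iota\lambda$ has support $\Pi(J)$.
\end{lemma}

\begin{proof}
Restriction to $A$ shows that the condition is necessary. It remains to see that, for $\alpha\in\Delta$, the form $\iota\alpha$ is a combination of $\Pi(\{\alpha\})$ with all coefficients positive.

The determinant of $M_0$ on the Lie algebra of $U_0\cap L_{\{\alpha\}}$ is a $K$-character, and in $E$ it is a positive multiple of $\alpha$. Its restriction to $A_v$ is the sum, with multiplicities, of the positive $K_v$-roots of $L_{\{\alpha\}}$ that are non-trivial on $A$. These roots are supported in $\Pi(\{\alpha\})\cap\Pi_v$, and they include the highest root of each component of this set.
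\end{proof}

\begin{lemma}\label{lem:d}
We have $d=\min\{\dep\iota\lambda\mid 0\ne\lambda\in\Lambda\}$.
\end{lemma}

\begin{proof}
Let $J$ be a block, and let $\lambda$ be the sum of the positive roots in the span of $J$. Then $\lambda$ has support $J$, pairs non-negatively with $J$, and is orthogonal to $I\setminus J$. So $\lambda\in\Lambda$ and $\dep\iota\lambda=d(J)$.

Conversely, let $0\ne\lambda\in\Lambda$ be a non-negative combination of $\Delta$ with support $J'$. A simple root outside $J'$ but adjacent to it pairs negatively with $\lambda$, and so it does not lie in $I$. Hence $J'$ contains every component of $I$ that meets $J'$ or is adjacent to it. If there is no such component, then $J'$ is orthogonal to $I$. In both cases $J'$ contains a block, and $\dep\iota\lambda=d(J')\ge d$.
\end{proof}

\section{The associated buildings}\label{sec:buildings}

In Sections~\ref{sec:buildings} to~\ref{sec:descent} the global field is irrelevant. Everything applies to any finite family of connected semisimple groups over non-archimedean local fields $K_v$ of any characteristic. References for the following facts are \cite{BrT,Tits,AB}.
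\begin{itemize}
\item $G_S$, $B_S$ and $U_S$ are the products over $v\in S$ of $G(K_v)$, $B_v(K_v)$ and $U_v(K_v)$.
\item $X$ is the product of the Bruhat--Tits buildings of the groups $G(K_v)$. It is a locally finite CAT(0) complex, scaled so that all cells have diameter at most $1$. Cells are closed, $X^{(m)}$ is the $m$-skeleton, and $\Ball(x,R)$ is the closed ball. The group $G_S$ acts properly by cellular isometries.
\item $V$ is identified with the apartment of the tori $A_v$, the origin being a special vertex $o$.
\item $\partial X$ is the spherical building at infinity. Its apartments are the boundaries of the apartments of $X$. The group $B_S$ is the stabilizer of the chamber $\sigma^+\subseteq\partial V$ on which all $a\in\Pi$ are non-negative. The opposite chamber in $\partial V$ is $\sigma^-$.
\item $\rho\colon X\to V$ is the retraction given by $\rho(uy)=y$ for $u\in U_S$ and $y\in V$. It is $1$-Lipschitz.
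\item $\nu\colon B_S\to V$ is defined by $\theta(\nu(b))=\log|\theta(b_v)|_v$ for $K_v$-characters $\theta$ of $B_v$. Its image is a lattice, and $\rho(bx)=\rho(x)+\nu(b)$.
\item $D_0$ is a constant such that every ball of radius $D_0$ meets every $B_S$-orbit. It exists because $B_S$ acts cocompactly.
\end{itemize}

A chamber $\sigma$ of $\partial X$ opposite $\sigma^+$ has the form $u\sigma^-$ for a unique $u\in U_S$, and $uV$ is the only apartment with $\sigma^+$ and $\sigma$ in its boundary. We say that a chamber $\sigma$ is \emph{$D$-close} to $x\in X$ if it is opposite $\sigma^+$ and this apartment meets $\Ball(x,D)$. This relation is invariant under $B_S$.

\begin{obs}\label{obs:compact}
A set $\Omega\subseteq U_S$ is relatively compact if and only if there is a $D$ such that $u\sigma^-$ is $D$-close to $o$ for all $u\in\Omega$.
\end{obs}

Indeed, $\dist(uy,o)\le D$ with $y\in V$ implies $|y|=|\rho(uy)|\le D$, whence $\dist(uo,o)\le2D$, and the action is proper. The other direction is clear.

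For $\Psi\subseteq\Pi$, the equations $a=0$ for $a\notin\Psi$ define a face of $\sigma^-$ of dimension $|\Psi|-1$. For any chamber $\sigma$ of $\partial X$, let $\sigma_\Psi$ be its face of the same type.

\begin{lemma}\label{lem:ray}
Let $\theta\ne0$ have finite depth and support $\Psi$. There is an $\varepsilon>0$ with the following property. If $\sigma$ is $D$-close to $x$, and $x'$ lies on the ray from $x$ to a point of $\sigma_\Psi$, then
\[
 \theta\rho(x')\le\theta\rho(x)+2D|\theta|-\varepsilon\dist(x,x').
\]
\end{lemma}

\begin{proof}
Choose $\varepsilon$ so that $\theta\le-\varepsilon$ on the unit vectors of $V$ pointing to $\sigma^-_\Psi$. Write $\sigma=u\sigma^-$, and take a ray in $uV$ that starts in $\Ball(x,D)$ and is asymptotic to the given one. On $uV$ the map $\rho$ equals $u^{-1}$, so $\theta\rho$ decreases along this ray at rate at least $\varepsilon$. The two rays stay within distance $D$ of each other.
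\end{proof}

We also need the passage to a Levi subgroup \cite[Section~7.6]{BrT}. Let $M_\Psi N_\Psi$ be the Levi decomposition of the standard parabolic subgroup of $G_S$ with simple roots $\Psi$. The subcomplex $M_\Psi V$ is isometric to $X_\Psi\times V^\Psi$. Here $X_\Psi$ is the building of the semisimple part of $M_\Psi$, and $V^\Psi$ is the common kernel of the roots in $\Psi$.

Every $N_\Psi$-orbit meets $M_\Psi V$, because $X=U_SV$. It does so only once: an element of $N_\Psi$ fixes a subray of every ray in $M_\Psi V$ whose direction lies in $V^\Psi$ and is positive on $\Pi\setminus\Psi$. We obtain a retraction $X\to M_\Psi V$, given on each cell by an element of $N_\Psi\le U_S$. Projecting to the first factor yields the following.

\begin{obs}\label{obs:levi}
There is a continuous map $\pi\colon X\to X_\Psi$ that has an isometric section and satisfies $\theta\rho=\theta\rho_\Psi\pi$ for all $\theta$ in the span of $\Psi$. Here $\rho_\Psi\colon X_\Psi\to V/V^\Psi$ is the analogue of $\rho$.
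\end{obs}

Finally, a proper map from a complex of dimension at most $m$ to $X$ can be \emph{swept} into $X^{(m)}$ by pushing it out of the cells of higher dimension, as in the proof of cellular approximation. During this homotopy each point stays in the smallest cell containing it, and points of $X^{(m)}$ do not move. Coning along geodesics and then sweeping gives:

\begin{obs}\label{obs:cone}
For $1\le j\le m$, every map $\Sph^{j-1}\to X^{(m)}\cap\Ball(x,R)$ extends to a map of the $j$-disk into $X^{(m)}\cap\Ball(x,R+1)$.
\end{obs}

\section{Generic apartments}\label{sec:generic}

For opposite chambers $\tau$ and $\sigma$ of $\partial X$, let $[\tau,\sigma]$ be the apartment of $\partial X$ containing both. The next lemma is a general position statement with a uniform bound.

\begin{lemma}\label{lem:generic}
For all $N$ and $D$ there is a $D'$ with the following property. If $\sigma_1,\dots,\sigma_N$ are $D$-close to a point $x$, then there is a chamber $\tau$ opposite all $\sigma_i$ such that every chamber of every $[\tau,\sigma_i]$ is $D'$-close to $x$.
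\end{lemma}

\begin{proof}
Fix $v\in S$. Let $B_v^-\ge A_v$ be the parabolic subgroup opposite $B_v$, with unipotent radical $U_v^-$. Multiplication identifies $U_v^-\times B_v$ and $U_v\times B_v^-$ with dense open $K_v$-subvarieties of $G$. A connected group is the product of any two dense open subsets. So over an algebraic closure
\[
 G=(U_v^-B_v)(U_vB_v^-)=U_v^-U_vB_v^- .
\]
Choose representatives $\dot w\in G(K_v)$ for the Weyl group of $A_v$. By the displayed equation, for each $\dot w$ the open set $\{u^-\in U_v^-\mid u^-\dot w\in U_vB_v^-\}$ is non-empty. Since $U_v^-$ is irreducible,
\[
 O_v:=\{u^-b\in U_v^-B_v\mid u^-\dot w\in U_vB_v^-\text{ for all }\dot w\}
\]
is a dense open subvariety of $G$.

The set $O:=\prod_{v\in S}O_v(K_v)$ is open in $G_S$. Let $w$ now range over the product of the Weyl groups. For $g=u^-b\in O$, the chamber $g\sigma^+=u^-\sigma^+$ is opposite $\sigma^-$. The apartment $[g\sigma^+,\sigma^-]=u^-\partial V$ consists of the chambers $u^-\dot w\sigma^-=u_w(g)\sigma^-$, where $u_w(g)$ is the $U_S$-component of $u^-\dot w$. The maps $u_w\colon O\to U_S$ are continuous. More generally, if $u\in U_S$ and $u^{-1}g\in O$, then $g\sigma^+$ is opposite $u\sigma^-$, and $[g\sigma^+,u\sigma^-]$ consists of the chambers
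\[
 u\,u_w(u^{-1}g)\,\sigma^- .
\]

Using $B_S$, and changing the constants by $D_0$, we may assume $x=o$. By Observation~\ref{obs:compact} we then have $\sigma_i=u_i\sigma^-$, where the $u_i$ lie in a compact set $\Omega$ depending only on $D$. Each $G(K_v)$ is Zariski dense in $G$. So for every tuple $(u_1,\dots,u_N)\in\Omega^N$ there is a $g\in G_S$ with $u_i^{-1}g\in O$ for all $i$. The same $g$ works on a compact neighborhood of the tuple, and on this neighborhood the elements $u_iu_w(u_i^{-1}g)$ stay in a compact set. Finitely many such neighborhoods cover $\Omega^N$. Now take $\tau=g\sigma^+$ and apply Observation~\ref{obs:compact} again.
\end{proof}

As a first consequence, a form of depth $k$ gives rise to essential $(k-1)$-spheres.

\begin{prop}\label{prop:spheres}
Let $\theta$ have depth $k$, where $0<k<\infty$. For every $T>0$ there is an $R$ such that, for every $x\in X$, some map
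\[
 z\colon\Sph^{k-1}\to\Ball(x,R)\cap\{\theta\rho\le\theta\rho(x)-T\}
\]
represents a non-zero class in $\rH_{k-1}(\{\theta\rho<\theta\rho(x)\};\Z)$.
\end{prop}

\begin{proof}
We first find a $k$-dimensional flat $F\subseteq X$, a point $y\in F$ and a continuous retraction $q\colon X\to F$ such that $\theta\rho$ is constant on $q^{-1}(y)$ and tends to $-\infty$ as one leaves the compact subsets of $F$. By Observation~\ref{obs:levi} it suffices to do this when the support of $\theta$ is all of $\Pi$, so that $k=\dim X$. Lemma~\ref{lem:generic} with $N=1$ provides an apartment $F$ all of whose chambers at infinity are opposite $\sigma^+$. Let $y$ be an interior point of a chamber of $F$, and let $q$ be the retraction onto $F$ centered at that chamber. Then $q^{-1}(y)=\{y\}$, and Lemma~\ref{lem:ray} gives the behavior at infinity.

Given $T$, choose a round sphere $z_0$ about $y$ in $F$ on which $\theta\rho\le\theta\rho(y)-T$. The map $q$ sends $\{\theta\rho<\theta\rho(y)\}$ into $F\setminus\{y\}$, where $z_0$ is homologically non-trivial. So $z_0$ is non-trivial in $\{\theta\rho<\theta\rho(y)\}$.

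To treat a general point $x$, fix $b_0\in B_S$ with $\theta\nu(b_0)\ge D_0|\theta|$. Choose $b_1\in B_S$ with $\dist(b_1y,x)\le D_0$, and put $b=b_1b_0$. Then $\theta\rho(by)\ge\theta\rho(x)$ and $\dist(by,x)\le D_1:=D_0+\dist(b_0y,y)$. Construct $z_0$ for $T+D_1|\theta|$ in place of $T$. Then $z=bz_0$ has the required properties.
\end{proof}

Below this dimension we will find no obstruction. We need a standard variant of the Solomon--Tits theorem; compare \cite{Bjorner}.

\begin{lemma}\label{lem:shell}
Let $Z$ be a finite non-empty union of apartments of $\partial X$ that share a chamber $\tau$, and let $\emptyset\ne\Psi\subseteq\Pi$. Then the union $Z_\Psi$ of the faces $\sigma_\Psi$, for all chambers $\sigma$ of $Z$, is $(|\Psi|-2)$-connected.
\end{lemma}

\begin{proof}
List the chambers of $Z$ by non-decreasing gallery distance from $\tau$. For $\sigma\ne\tau$, let $r(\sigma)$ be the face spanned by those vertices of $\sigma$ whose opposite panel lies in a chamber closer to $\tau$. This face is non-empty. A face of $\sigma$ contains $r(\sigma)$ if and only if the projection of $\tau$ to that face is $\sigma$. In this case the face lies in no earlier chamber. Otherwise the projection is an earlier chamber, and it belongs to $Z$ because apartments are convex.

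Thus $\sigma_\Psi$ has either occurred before, or it is attached along the union of those of its facets that do not contain $r(\sigma)$. This union is contractible or is the whole boundary of $\sigma_\Psi$. Hence $Z_\Psi$ is homotopy equivalent to a wedge of $(|\Psi|-1)$-spheres.
\end{proof}

\begin{Def}
An \emph{$m$-shift of width $D$} is a continuous map $\varphi\colon X^{(m)}\to X^{(m)}$ with $\dist(x,\varphi(x))\le D$ for all $x$. No equivariance is required.
\end{Def}

\begin{prop}\label{prop:shift}
Let $\theta\in V^*$ and $0\le m<\dep\theta$. For every $T$ there is an $m$-shift $\varphi$ with $\theta\rho\varphi\le\theta\rho-T$.
\end{prop}

\begin{proof}
We construct a map $\xi\colon X^{(m)}\to\partial X$, continuous for the cone topology, and constants $c$ and $\varepsilon>0$ such that
\begin{equation}\label{eq:flow}
 \theta\rho(x_t)\le\theta\rho(x)+c-\varepsilon t\qquad\text{for all }x\in X^{(m)},\ t\ge0.
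\end{equation}
Here $x_t$ is the point at distance $t$ from $x$ on the ray to $\xi(x)$. This suffices: the map $x\mapsto x_t$ is continuous, and for large $t$ sweeping it into $X^{(m)}$ gives the desired shift, of width $t+1$.

Suppose first that $\theta_a<0$ for some $a\in\Pi$. Let $\xi$ be constant, equal to the vertex of $\sigma^+$ at which all other simple roots vanish. The ray from $x$ to $\xi$ lies in an apartment $uV$, and $\theta\rho$ decreases along it at a fixed positive rate.

Now let $\theta$ have finite depth and support $\Psi$, so that $m\le|\Psi|-1$. We assign to each cell $e$ of $X$ a subcomplex $Z(e)\subseteq\partial X$ such that:
\begin{enumerate}
\item $Z(e)$ is a union of apartments with a common chamber;
\item $Z(e')\subseteq Z(e)$ for each face $e'$ of $e$;
\item $Z(e)$ has at most $N_j$ chambers, and each is $R_j$-close to every point of $e$, where $N_j$ and $R_j$ depend only on $j=\dim e$.
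\end{enumerate}
For a vertex $e$, choose $u\in U_S$ with $e\in uV$ and put $\mathcal F=\{u\sigma^-\}$. For a cell of positive dimension, let $\mathcal F$ be the set of chambers of the complexes $Z(e')$ already assigned to its proper faces. In either case the size of $\mathcal F$, and the closeness of its members to a point of $e$, are bounded in terms of $\dim e$. Lemma~\ref{lem:generic} provides a chamber $\tau$, and $Z(e):=\bigcup_{\sigma\in\mathcal F}[\tau,\sigma]$ satisfies (1) to (3).

By Lemma~\ref{lem:shell}, each $Z(e)_\Psi$ is $(m-1)$-connected. We can therefore define $\xi$ by induction on the skeleta of $X^{(m)}$ so that $\xi(e)\subseteq Z(e)_\Psi$ for every cell $e$. Property (3) and Lemma~\ref{lem:ray} give \eqref{eq:flow}.
\end{proof}

\section{From local to global descent}\label{sec:descent}

A directed system of groups or pointed sets is \emph{essentially trivial} if each term maps trivially to some later term. An increasing family of spaces is \emph{essentially $(m-1)$-connected} if its systems of homotopy groups $\pi_j$, $j<m$, are essentially trivial. These properties do not change if the family is replaced by a \emph{cofinal} one, meaning that each member of either family is contained in a member of the other.

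Let $f\colon X\to[0,\infty)$ be $\kappa$-Lipschitz, with $\kappa\geq1$, and put $X[r]:=\{f\le r\}$.

\begin{prop}\label{prop:descent}
Let $m\ge0$. Assume that there is a $D$ with the following property.
\begin{itemize}
\item[$(*)$] For every $R$ there is an $r$ such that, whenever $f(x)\ge r$, some $m$-shift $\varphi$ of width $D$ satisfies $f\varphi\le f-1$ on $X^{(m)}\cap\Ball(x,R)$.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item The family $(X[r])_r$ is essentially $(m-1)$-connected.
\item There are constants $r_*$ and $\ell_*$ such that, for $s\ge r_*$, every map $\Sph^m\to X[s]$ is homotopic within $X[s+\ell_*]$ to a map into $X[r_*]$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: local fillings.} Put $\ell:=\kappa(D+1)$. We claim that for every $R$ there is an $R'$ such that the following holds once $f(x)$ is large enough in terms of $R$. For $1\le j\le m$ and any $s$, every map
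\[
 z\colon\Sph^{j-1}\to X^{(m)}\cap\Ball(x,R)\cap X[s]
\]
extends to a disk in $X^{(m)}\cap\Ball(x,R')\cap X[s+\ell]$. The point is that $\ell$ does not depend on $R$.

Observation~\ref{obs:cone} gives a filling $w$ in $X^{(m)}\cap\Ball(x,R+1)$. It lies in $X[s+N]$, where $N:=\lceil\kappa(2R+1)\rceil$. Take $\varphi$ from $(*)$ for the radius $R+1+ND$. Then $\varphi^Nw$ and all $\varphi^iz$ with $i\le N$ lie in $X[s]$. The geodesic homotopies from $\varphi^{i-1}z$ to $\varphi^iz$ lie in $X[s+\kappa D]$. Together with $\varphi^Nw$ they fill $z$. Sweeping this disk into $X^{(m)}$ proves the claim with $R'=R+2+ND$.

\emph{Step 2: one map at all large heights.} Fix an integer $N'\ge m\ell+\kappa+1$. For $j=0,\dots,m$ we find constants $r_j$ and $R_j$, and a map $\Phi$ to $X^{(m)}$ defined on the union of the cells $e\subseteq\{f\ge r_j\}$ of dimension at most $j$, such that for each of these cells
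\[
 \Phi(e)\subseteq\Ball(x,R_j)\quad\text{for all }x\in e,\qquad \max_ef\Phi\le\max_ef-N'+j\ell .
\]
For a vertex $x$ put $\Phi(x):=\varphi^{N'}(x)$, where $\varphi$ is given by $(*)$ for the point $x$ and the radius $N'D$. To pass from $j-1$ to $j$, choose $r_j\ge r_{j-1}$ so large that Step~1 applies with $R=R_{j-1}$, and use it to extend $\Phi$ over each $j$-cell. Since $f$ varies by at most $\kappa$ on a cell, the final map satisfies $f\Phi\le f-1$.

\emph{Step 3: a global shift.} Let $r\ge0$ and $r':=\max(r_m,r+2\kappa)$. Define $\Phi_r$ to be the identity on the part of $X^{(m)}$ covered by cells that meet $X[r]$, and to be $\Phi$ on the cells of $X^{(m)}$ contained in $\{f\ge r'\}$. These two subcomplexes are disjoint. Let $\Phi_r$ fix the remaining vertices, and extend over the remaining cells by Observation~\ref{obs:cone}. The result is an $m$-shift of some width $D'$. It agrees with $\Phi$ wherever $f\ge r'+\kappa$. Therefore
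\[
 f\Phi_r\le\max(f-1,\,r''),\qquad\text{where } r'':=r'+\kappa+\kappa D'.
\]
So a sufficiently high power of $\Phi_r$ maps any given compact subset of $X^{(m)}$ into $X[r'']$.

For (1), sweep a sphere of dimension less than $m$ in $X[r]$ into $X^{(m)}$, and fill it there. The map $\Phi_r$ fixes the swept sphere, and a power of it moves the filling into $X[r'']$.

For (2), take $r=0$, $r_*:=r''$ and $\ell_*:=\kappa+\kappa D'$. Sweep the given sphere into $X^{(m)}\cap X[s+\kappa]$. Its images under the powers of $\Phi_0$ stay in $X[s+\kappa]$ and eventually lie in $X[r_*]$. Join consecutive images by geodesic homotopies.
\end{proof}

\section{Reduction theory}\label{sec:reduction}

We return to the global field. Absolute values are normalized so that the product formula holds.
\begin{itemize}
\item $\Ad$ is the ring of ad\`eles of $K$, and $|\cdot|$ is the id\`ele norm. We view $G_S$ as a factor of $G(\Ad)$ and embed $G(K)$ diagonally.
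\item $C=\prod_vC_v$ is a compact open subgroup of $G(\Ad)$ with $G(\Ad)=P_0(\Ad)C$, such that $\prod_{v\in S}C_v$ is the stabilizer of $o$. One takes stabilizers of special vertices, equal to the integral points of a fixed model for almost all $v$; see \cite[3.3.2 and 3.9]{Tits}.
\item $H\colon G(\Ad)\to E$ is defined by $\langle\lambda,H(pk)\rangle=\log|\lambda(p)|$ for $p\in P_0(\Ad)$, $k\in C$ and $K$-characters $\lambda$ of $P_0$.
\end{itemize}
The map $H$ is continuous and is a sum $\sum_vH_v$ of local terms. It satisfies $H(pg)=H(p)+H(g)$ for $p\in P_0(\Ad)$, it vanishes on $P_0(K)$, and its image is a lattice in $E$. If $\omega$ ranges over a compact set, then $H(g\omega)-H(g)$ is bounded independently of $g$.

We use the two basic theorems of reduction theory.

\begin{cit}[Harder \cite{Harder}; see also Springer \cite{Springer}]\label{cit:harder}
Let $L$ be a connected reductive $K$-group and $Q$ a minimal parabolic $K$-subgroup.
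\begin{enumerate}
\item There are a compact set $\Omega\subseteq L(\Ad)$ and a constant $c$ such that every element of $L(\Ad)$ has the form $\delta q\omega$ with $\delta\in L(K)$, $q\in Q(\Ad)$, $\omega\in\Omega$, and $\log|\alpha(q)|\ge-c$ for all simple roots $\alpha\in\Ch_K(Q)$.
\item $Q(K)$ is cocompact in the subgroup of $Q(\Ad)$ on which all $K$-characters have norm $1$.
\end{enumerate}
\end{cit}

The following consequences are of a classical kind. We include the proof because we need them for $P$ rather than for $G$.

\begin{lemma}\label{lem:adelic}
There is a constant $c$ such that the following hold for all $g\in G(\Ad)$.
\begin{enumerate}
\item Some $\gamma\in P(K)$ satisfies $\dist(H(\gamma g),\Lambda)\le c$.
\item $\langle\lambda,H(\gamma g)\rangle\le|\lambda|\,(|H(g)|+c)$ for all $\gamma\in P(K)$ and $\lambda\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $g=ulk$ with $u\in U_P(\Ad)$, $l\in L_I(\Ad)$ and $k\in C$. Decompose $l=\delta q\omega$ by Citation~\ref{cit:harder}(1) for $Q=P_0\cap L_I$. Then $H(\delta^{-1}g)=H(q)+H(\omega k)$. The inner products of this vector with the roots in $I$ are bounded below. So adding a fixed multiple of $\sum_{\alpha\in I}\varpi_\alpha$ moves it into $\Lambda$.

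(2) By the Bruhat decomposition, $\gamma=p_1\dot wp_2$ with $p_1,p_2\in P_0(K)$, where $\dot w\in L_I(K)$ belongs to a fixed set of representatives for the Weyl group $W_I$ of $L_I$. We show that
\begin{equation}\label{eq:bruhat}
 \langle\lambda,H(\gamma g)\rangle\le\langle w^{-1}\lambda,H(g)\rangle+c|\lambda|,
\end{equation}
which implies (2). Every $\lambda\in\Lambda$ is the sum of an element of $I^\perp$ and a non-negative combination of the $\varpi_\alpha$, $\alpha\in I$, with coefficients $O(|\lambda|)$. So it suffices to treat these two kinds of vectors.

Let $\lambda$ be a $K$-character of $P$. Then $|\lambda|_{\Ad}:=|\lambda(\cdot)|$ is trivial on the compact group $P(\Ad)\cap C$. Hence $\langle\lambda,H(pk)\rangle=\log|\lambda(p)|$ for all $p\in P(\Ad)$ and $k\in C$. The product formula gives $\langle\lambda,H(\gamma g)\rangle=\langle\lambda,H(g)\rangle$. By linearity this holds on all of $I^\perp$, and $w$ fixes $I^\perp$.

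Now let $\alpha\in I$. By Chevalley's theorem, the standard parabolic subgroup with simple roots $\Delta\setminus\{\alpha\}$ is the stabilizer of a line $Ky$ in a $K$-representation of $G$. Since $y$ is a highest weight vector whose line is not $G$-stable, $P_0$ acts on it by a positive multiple $\lambda$ of $\varpi_\alpha$. Choose a $K$-basis of weight vectors for $A$, and let $\|\cdot\|$ be the product over all places of the maximum norms in this basis. The compact group $C$ distorts $\|\cdot\|$ by a bounded factor. Thus
\[
 \langle\lambda,H(g')\rangle=-\log\|g'^{-1}y\|+O(1)\qquad\text{for }g'\in G(\Ad).
\]
Write $p_2g=uqk$ with $u\in U_0(\Ad)$, $q\in M_0(\Ad)$ and $k\in C$. Then $H(g)=H(q)$ and $H(\gamma g)=H(\dot wuq)$. The group $M_0$ acts on $y':=\dot w^{-1}y$ by the character $w^{-1}\lambda$. The vector $u^{-1}y'-y'$ lies in the sum of the weight spaces of $A$ of strictly higher weight, and $q$ preserves each weight space. Therefore
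\[
 \|q^{-1}u^{-1}y'\|\ge\|q^{-1}y'\|=|(w^{-1}\lambda)(q)|^{-1}\|y'\| .
\]
There are only finitely many vectors $y'$, so \eqref{eq:bruhat} follows.
\end{proof}

We transfer this to the building. For $\gamma\in P(K)$ define $H_\gamma\colon X\to E$ by
\[
 \langle\lambda,H_\gamma(x)\rangle=(\iota\lambda)(\rho(\gamma x))+\sum_{v\notin S}\langle\lambda,H_v(\gamma)\rangle ,
\]
and put
\[
 h(x):=\inf_{\gamma\in P(K)}|H_\gamma(x)| .
\]
The maps $H_\gamma$ have a common Lipschitz constant, so $h$ is Lipschitz. The Iwasawa decomposition of $G_S$ with respect to $B_S$ and $o$ shows that $H_\gamma(go)=H(\gamma g)$ for $g\in G_S$.

\begin{lemma}\label{lem:height}
There is a constant $c$ such that the following hold.
\begin{enumerate}
\item For each $x\in X$, some $\gamma\in P(K)$ satisfies $\dist(H_\gamma(x),\Lambda)\le c$.
\item $\langle\lambda,H_\gamma(x)\rangle\le|\lambda|\,(h(x)+c)$ for all $x\in X$, $\gamma\in P(K)$ and $\lambda\in\Lambda$.
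\item The sublevel sets of $h$ are cofinal with the metric neighborhoods of $\Gamma o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every point of $X$ lies within $D_0$ of a point $go$ with $g\in G_S$, so it suffices to consider such points. Then (1) is Lemma~\ref{lem:adelic}(1). For (2), apply Lemma~\ref{lem:adelic}(2) to $\gamma\delta^{-1}$ and $\delta g$, and take the infimum over $\delta\in P(K)$.

In (3) we may replace $\Gamma$ by the commensurable group $P(K)\cap G_SC$. Then $h$ is $\Gamma$-invariant, and hence bounded on each neighborhood of $\Gamma o$. Conversely, fix $r$. By Citation~\ref{cit:harder}(2), and because the image of $H$ is a lattice, the set $\{|H|<r\}$ is contained in $P_0(K)\Omega$ for some compact $\Omega\subseteq G(\Ad)$. Finitely many left cosets of the open subgroup $G_SC$ cover $\Omega$. So $P(K)\cap\Omega G_S$ is contained in finitely many cosets $\delta_i\Gamma$.

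If $h(go)<r$, then $\delta g\in\Omega$ for some $\delta\in P(K)$. Thus $\delta=\delta_i\gamma$ with $\gamma\in\Gamma$, and $\gamma g\in\delta_i^{-1}\Omega$. Hence the point $\gamma go$ lies in a bounded set that depends only on $r$.
\end{proof}

\section{Connectivity and finiteness properties}\label{sec:proof}

We prove a statement that covers Theorem~A and the geometric invariants at once. For Theorem~A alone, one may put $\mu=0$ throughout. Let
\begin{itemize}
\item $P_S:=\prod_{v\in S}P(K_v)$ and $\Ch_S(P):=\bigoplus_{v\in S}\Ch_{K_v}(P)\subseteq V^*$;
\item $\chi_\mu\colon P_S\to\R$, for $\mu\in\Ch_S(P)$, be the homomorphism that depends linearly on $\mu$ and equals $p\mapsto-\log|\mu(p_v)|_v$ when $\mu$ is a $K_v$-character of $P$.
\end{itemize}
As $\chi_\mu$ vanishes on compact subgroups, the Iwasawa decomposition gives $\mu\rho(po)=-\chi_\mu(p)$ for $p\in P_S$. Approximating $x$ by a point of $B_So$, we get
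\begin{equation}\label{eq:equiv}
 |\mu\rho(px)-\mu\rho(x)+\chi_\mu(p)|\le2D_0|\mu|\qquad\text{for }p\in P_S,\ x\in X.
\end{equation}

Fix $\mu\in\Ch_S(P)$ with $\mu=0$ or $\mu\notin\iota E$. Write $s_+:=\max(s,0)$ and $s_-:=\max(-s,0)$. We consider the Lipschitz function
\[
 f:=\sqrt{h^2+(\mu\rho)_+^2}
\]
and its sublevel sets $X[r]$. Let $\mathcal D$ be the compact set of all unit vectors $(\lambda,t)\in\Lambda\times[0,\infty)$, where we require $t=0$ if $\mu=0$. None of the forms $\iota\lambda+t\mu$ with $(\lambda,t)\in\mathcal D$ is zero. So, by Lemma~\ref{lem:d}, the number
\[
 n:=\min\{\dep(\iota\lambda+t\mu)\mid(\lambda,t)\in\mathcal D\}
\]
satisfies $1\le n\le d$, and $n=d$ if $\mu=0$.

\begin{theorem}\label{thm:main}
The family $(X[r])_r$ is essentially $(n-2)$-connected, and the system $(\rH_{n-1}(X[r];\Z))_r$ is not essentially trivial.
\end{theorem}

Let $c$ be the constant of Lemma~\ref{lem:height}. To $\gamma\in P(K)$ and $(\lambda,t)\in\mathcal D$ we associate the function
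\[
 \beta(y):=\langle\lambda,H_\gamma(y)\rangle+t\,\mu\rho(y).
\]
Lemma~\ref{lem:height}(2) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:below}
 \beta\le f+c\quad\text{on all of }X.
\end{equation}
On suitable balls the reverse inequality holds as well.

\begin{lemma}\label{lem:linear}
For every $R$ there is an $s_0$, independent of $\gamma$ and $(\lambda,t)$, with the following property. If $s\ge s_0$ and $x\in X$ satisfy
\[
 |H_\gamma(x)-s\lambda|\le c\qquad\text{and}\qquad(\mu\rho(x))_+=st,
\]
then $f\le\beta+1$ on $\Ball(x,R)$.
\end{lemma}

\begin{proof}
For $y\in\Ball(x,R)$ put $w:=(H_\gamma(y),(\mu\rho(y))_+)\in E\oplus\R$. Then $f(y)\le|w|$, and $w$ lies within a distance $R'$ of $s(\lambda,t)$, where $R'$ depends only on $R$. The component $p$ of $w$ along the unit vector $(\lambda,t)$ is at least $s-R'$, and the orthogonal component has length at most $R'$. For $s>R'$ it follows that
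\[
 f(y)\le p+\frac{R'^2}{2(s-R')},\qquad\text{where } p=\beta(y)+t\,(\mu\rho(y))_- .
\]
If the last summand is not zero, then $\mu\rho(x)=st>0>\mu\rho(y)$. In that case $st$ and $(\mu\rho(y))_-$ are both at most $|\mu|R$, and the summand is at most $(|\mu|R)^2/s$. So both error terms tend to $0$ as $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We verify condition $(*)$ of Proposition~\ref{prop:descent} for $m=n-1$. Put $c_1:=c+1+4D_0|\mu|$. For each form $\theta=\iota\lambda+t\mu$ with $(\lambda,t)\in\mathcal D$, Proposition~\ref{prop:shift} provides an $m$-shift, of some width $D_\theta$, that lowers $\theta\rho$ by at least $c_1+2$. The same shift lowers $\theta'\rho$ by at least $c_1+1$ whenever $|\theta'-\theta|\le1/D_\theta$. Since $\mathcal D$ is compact, there is one constant $D$ such that each of these forms is lowered by at least $c_1+1$ by some $m$-shift of width $D$.

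Let $R$ be given, and let $f(x)$ be large. By Lemma~\ref{lem:height}(1) there are $\gamma\in P(K)$ and $\lambda_0\in\Lambda$ with $|H_\gamma(x)-\lambda_0|\le c$. Write
\[
 (\lambda_0,(\mu\rho(x))_+)=s\,(\lambda,t)\quad\text{with }(\lambda,t)\in\mathcal D,
\]
and note that $s\ge f(x)-c$. By \eqref{eq:below} and Lemma~\ref{lem:linear}, we have $-c\le f-\beta\le1$ on $\Ball(x,R+D)$ as soon as $f(x)$ is large enough in terms of $R$. Put $\theta:=\iota\lambda+t\mu$. By the definition of $H_\gamma$ and by \eqref{eq:equiv}, the function $\beta-\theta\rho\gamma$ varies by at most $4D_0|\mu|$ on $X$. Hence $f-\theta\rho\gamma$ varies by at most $c_1$ on $\Ball(x,R+D)$. If $\varphi$ is the shift chosen for $\theta$, then $\gamma^{-1}\varphi\gamma$ is an $m$-shift of width $D$ that lowers $f$ by at least $1$ on $X^{(m)}\cap\Ball(x,R)$. This proves $(*)$, and Proposition~\ref{prop:descent}(1) gives the first assertion.

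For the second assertion, let $r_*$ and $\ell_*$ be as in Proposition~\ref{prop:descent}(2). Choose $(\lambda,t)\in\mathcal D$ such that $\theta=\iota\lambda+t\mu$ has depth $n$. Take $\gamma=1$, so that $\beta=\theta\rho$. Let $R$ be given by Proposition~\ref{prop:spheres} for $T:=\ell_*+c+2$.

The linear map $H_1|_V\colon V\to E$ is the transpose of $\iota$ and hence is onto. If $\mu\ne0$, then $(H_1|_V,\mu)\colon V\to E\oplus\R$ is onto as well, because $\mu\notin\iota E$. So for every $s>0$ there is an $x\in V$ with $H_1(x)=s\lambda$ and $\mu(x)=st$. This point has $\theta\rho(x)=s$. Proposition~\ref{prop:spheres} gives an $(n-1)$-sphere $z$ in $\Ball(x,R)\cap\{\theta\rho\le s-T\}$ that is homologically non-trivial in $\{\theta\rho<s\}$.

Let $s$ be large. By Lemma~\ref{lem:linear}, the sphere $z$ lies in $X[s-T+1]$. So it is homotopic within $X[s-T+1+\ell_*]=X[s-c-1]$ to a sphere in $X[r_*]$. By \eqref{eq:below}, we have $X[s-c-1]\subseteq\{\theta\rho<s\}$. Therefore the map
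\[
 \rH_{n-1}(X[r_*];\Z)\to\rH_{n-1}(X[s-c-1];\Z)
\]
is non-zero for all large $s$.
\end{proof}

\begin{cit}[{Brown \cite[Theorems~2.2 and~3.2]{Brown}}]\label{cit:brown}
Let a group act cellularly and with finite cell stabilizers on a contractible complex, and let the complex be exhausted by an increasing family of cocompact invariant subcomplexes. The group is of type $\mathrm F_m$ if and only if the family is essentially $(m-1)$-connected. It is of type $\mathrm{FP}_m$ if and only if the reduced homology of the family is essentially trivial in all degrees less than $m$.
\end{cit}

\begin{proof}[Proof of Theorem~A]
The group $\Gamma$ is discrete in $G_S$, so it acts on $X$ with finite stabilizers. The unions of the cells that meet the $r$-neighborhood of $\Gamma o$ are cocompact and exhaust $X$. By Lemma~\ref{lem:height}(3) they are cofinal with the sublevel sets of $h$. Apply Theorem~\ref{thm:main} with $\mu=0$, where $f=h$ and $n=d$, and then Citation~\ref{cit:brown}.
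\end{proof}

\section{The geometric invariants}\label{sec:sigma}

For a group $\Gamma$ of type $\mathrm F_m$, the invariants $\Sigma^m(\Gamma)\subseteq\Sigma^m(\Gamma;\Z)$ of Bieri, Neumann, Strebel and Renz are sets of non-zero homomorphisms $\chi\colon\Gamma\to\R$; see \cite{Renz,BR}. The following description can serve as a definition. Give $\Gamma_\chi:=\{\gamma\mid\chi(\gamma)\ge0\}$ the restriction of a word metric of $\Gamma$.

\begin{cit}[Bux, Hartmann and Quintanilha \cite{BHQ1,BHQ2}]\label{cit:rips}
We have $\chi\in\Sigma^m(\Gamma)$ if and only if the family of Vietoris--Rips complexes of $\Gamma_\chi$ is essentially $(m-1)$-connected. We have $\chi\in\Sigma^m(\Gamma;\Z)$ if and only if the reduced homology of this family is essentially trivial in all degrees less than $m$.
\end{cit}

The invariants control the subgroups above the commutator subgroup.

\begin{cit}[Renz \cite{Renz}; Bieri and Renz \cite{BR}]\label{cit:renz}
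Let $\Gamma$ be of type $\mathrm F_m$. A subgroup containing $[\Gamma,\Gamma]$ is of type $\mathrm F_m$ if and only if every non-zero $\chi$ that vanishes on it lies in $\Sigma^m(\Gamma)$. The same holds for $\mathrm{FP}_m$ and $\Sigma^m(\Gamma;\Z)$.
\end{cit}

Let $\Gamma\le P(K)$ be $S$-arithmetic again. By Theorem~A, its invariants are defined for $m<d$. Call a homomorphism $\Gamma\to\R$ \emph{algebraic} if it is the restriction of $\chi_\mu$ for some $\mu\in\Ch_S(P)$.

\begin{theorem}\label{thm:sigma}
Let $1\le m<d$, and let $\chi\colon\Gamma\to\R$ be non-zero and algebraic. The following are equivalent:
\begin{enumerate}
\item $\chi\notin\Sigma^m(\Gamma)$;
\item $\chi\notin\Sigma^m(\Gamma;\Z)$;
\item $\chi=\chi_\mu|_\Gamma$ for some $\mu\in\Ch_S(P)$ that is a positive combination of at most $m$ elements of $\Pi$.
\end{enumerate}
If $G$ is split over $K$ and $d\ge2$, then every homomorphism $\Gamma\to\R$ is algebraic.
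\end{theorem}

For non-split groups we make no claim about homomorphisms that are not algebraic. Before giving the proof, we draw two consequences.

Let $B=TU$ be a Borel subgroup of a Chevalley group. Then $\Ch_S(B)=V^*$, and the elements of $\Pi$ give the homomorphisms $\chi_{\alpha,v}:=-\log|\alpha(\cdot)|_v$ for $\alpha\in\Delta$ and $v\in S$.

\begin{cor}\label{cor:borel}
Let $1\le m<|S|$. A non-zero homomorphism lies outside $\Sigma^m(B(\OS))$ if and only if it is a positive combination of at most $m$ of the $\chi_{\alpha,v}$. A group $\Gamma'$ with $U(\OS)\le\Gamma'\le B(\OS)$ is of type $\mathrm F_m$, or equivalently of type $\mathrm{FP}_m$, if and only if no such homomorphism vanishes on it. It is never of type $\mathrm{FP}_{|S|}$.
\end{cor}

\begin{proof}
The first two claims follow from Theorem~\ref{thm:sigma} and Citation~\ref{cit:renz}. The quotient $B(\OS)/\Gamma'$ is finitely generated abelian. So if $\Gamma'$ were of type $\mathrm{FP}_{|S|}$, then $B(\OS)$ would be too, contrary to Theorem~A.
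\end{proof}

For comparison, the lower bound for the complement of $\Sigma^m$ in \cite{Bux} admits only simple roots at pairwise distinct places, and the upper bound admits all positive roots (in our sign convention).

Abels' group $\mathcal A_k(\OS)$ consists of the upper triangular matrices in $\mathrm{GL}_k(\OS)$ whose first and last diagonal entries are $1$. The next result confirms a conjecture of Santos Rego \cite[Section~1.2]{SR2} for all $S$-arithmetic rings of positive characteristic.

\begin{cor}\label{cor:abels}
For $k\ge2$, the finiteness length of $\mathcal A_k(\OS)$ is $\min(k-2,\,|S|-1)$.
\end{cor}

\begin{proof}
Let $B$ be the standard Borel subgroup of $\mathrm{PGL}_k$. Then $\mathcal A_k(\OS)$ is isomorphic to the kernel of the highest root $\sum_{\alpha\in\Delta}\alpha\colon B(\OS)\to\OS^\times$. By Corollary~\ref{cor:borel} we may assume $|S|\ge2$. By Dirichlet's unit theorem, the linear relations among the $\chi_{\alpha,v}$ are generated by $\sum_v\chi_{\alpha,v}=0$ for $\alpha\in\Delta$. Moreover, the non-zero homomorphisms that vanish on the kernel are the sums $\sum_{\alpha,v}c_v\chi_{\alpha,v}$ in which the $c_v$ are not all equal.

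Any other expression for such a homomorphism has coefficients of the form $c_v+b_\alpha$. If these are all non-negative, then they are positive for all $k-1$ simple roots at a place where $c_v$ is maximal. Exactly $k-1$ terms occur for $(c_v)=(1,0,\dots,0)$. Now apply Corollary~\ref{cor:borel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sigma}]
A $K$-character of $P$ maps $\Gamma$ into $\OS^\times$, because $\Gamma$ is relatively compact in $P(K_v)$ for $v\notin S$. By the product formula, $\chi_{\iota\lambda}$ therefore vanishes on $\Gamma$ for all $\lambda\in I^\perp$.

Write $\chi=\chi_\mu|_\Gamma$. If $\mu=\iota\lambda$ for some $\lambda\in E$, then $\lambda$ is the restriction to $A$ of an element of $\Ch_{K_v}(P)$. It is then $W_I$-invariant, so $\lambda\in I^\perp$ and $\chi=0$. Thus $\mu\notin\iota E$, and Section~\ref{sec:proof} applies to $\mu$.

The sublevel sets of $f$ are cofinal with the metric neighborhoods of $\Gamma_\chi o$. Indeed, $f$ is bounded on $\Gamma_\chi o$, since $\mu\rho(\gamma o)=-\chi(\gamma)$. Conversely, let $f(x)\le r$. By Lemma~\ref{lem:height}(3), the point $x$ lies within some distance $r'=r'(r)$ of a point $\gamma o$, and then $\chi(\gamma)\ge-r-r'|\mu|$. Fix $\gamma_0\in\Gamma$ with $\chi(\gamma_0)\ge r+r'|\mu|$. Then $\gamma\gamma_0\in\Gamma_\chi$, and $\dist(x,\gamma\gamma_0o)\le r'+\dist(o,\gamma_0o)$.

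Balls in $X$ are convex. So the union of the open $r$-balls about the points $\gamma o$, $\gamma\in\Gamma_\chi$, is homotopy equivalent to the nerve of this cover, compatibly with increasing $r$. Since $\Gamma$ acts properly, these nerves are cofinal with the Vietoris--Rips complexes of $\Gamma_\chi$. By Theorem~\ref{thm:main} and Citation~\ref{cit:rips}, each of (1) and (2) is equivalent to $n\le m$. Elements of $\mathcal D$ with $t=0$ give forms of depth at least $d>m$. So $n\le m$ means that
\begin{equation}\label{eq:crit}
 \dep(\mu+\iota\lambda)\le m\quad\text{for some }\lambda\in\Lambda .
\end{equation}
If (3) holds, we may use the $\mu$ given there, and \eqref{eq:crit} holds with $\lambda=0$.

Conversely, assume \eqref{eq:crit}. Write $\lambda=\lambda_1+\lambda_2$ with $\lambda_1$ in the span of $I$ and $\lambda_2\in I^\perp$. Then $\mu':=\mu+\iota\lambda_2$ lies in $\Ch_S(P)$ and also represents $\chi$. Recall that a dominant vector in the span of a root system is a non-negative combination of the simple roots. This applies to $\lambda_1$. By Lemma~\ref{lem:support}, the form $\iota\lambda_1$ is then a non-negative combination of the set $\Pi'\subseteq\Pi$ of local simple roots of $L_I$.

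It follows that the coefficients of $\mu'$ outside $\Pi'$ are non-negative. Now $\mu'$ is orthogonal to $\Pi'$, and distinct simple roots have non-positive inner product. So the part of $\mu'$ supported in $\Pi'$ is dominant for $\Pi'$, and its coefficients are non-negative too. Hence $\dep\mu'\le\dep(\mu'+\iota\lambda_1)\le m$, which is (3).

Finally, let $G$ be split and $d\ge2$. The common kernel $\Gamma_1\le\Gamma$ of the $K$-characters of $P$ is an $S$-arithmetic subgroup of $G_I\ltimes U_P$. Central isogenies of semisimple groups take $S$-arithmetic subgroups to $S$-arithmetic subgroups \cite[Section~I.3.2]{Margulis}. So the groups $\Gamma\cap U_P$ and $\Gamma\cap G_J$, where $J$ runs through the components of $I$, generate a subgroup of finite index in $\Gamma_1$. The first of these is a torsion group. The others have finite abelianization by Margulis' normal subgroup theorem \cite[Chapter~VIII]{Margulis}, which applies because $G_J$ is absolutely almost simple with sum of local ranks $d(J)\ge2$. Thus every homomorphism $\Gamma\to\R$ factors through $\Gamma/\Gamma_1$. The $K$-characters of $P$ embed this quotient in a power of $\OS^\times$, and so the homomorphism is algebraic by Dirichlet's unit theorem.
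\end{proof}

Section~\ref{sec:generic} is valid in characteristic $0$ as well, and there it settles Witzel's conjecture as described in \cite{Schesler}.

\begin{cor}\label{cor:witzel}
Let $B$ be a Borel subgroup of a Chevalley group of any type, let $N\ge2$, and let $m\ge1$. A non-zero homomorphism lies outside $\Sigma^m(B(\Z[1/N]))$ if and only if it is a positive combination of at most $m$ of the homomorphisms $-\log|\alpha(\cdot)|_p$, where $\alpha$ is a simple root and $p$ is a prime dividing $N$.
\end{cor}

\begin{proof}
Let $X$ be the product of the buildings over the fields $\mathbb Q_p$ with $p\mid N$. We use the reduction to $X$ from \cite{Schesler}. The group $B(\Z[1/N])$ acts cocompactly on $X$ with stabilizers of type $\mathrm F_\infty$, and its homomorphisms to $\R$ are the maps $-\theta\nu$, for unique $\theta\in V^*$. By \cite[Theorem~12.1]{BG}, such a non-zero homomorphism lies in $\Sigma^m$ if and only if the family of sets $\{\theta\rho\le r\}$ is essentially $(m-1)$-connected.

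Suppose $\dep\theta=k\le m$. Apply Proposition~\ref{prop:spheres} at a point $x$ with $\theta\rho(x)=T$. For every $T$, this gives a $(k-1)$-sphere in $\{\theta\rho\le0\}$ that is not null-homotopic in $\{\theta\rho<T\}$. So the family is not essentially $(m-1)$-connected.

Suppose $\dep\theta>m$. By Proposition~\ref{prop:shift}, some $m$-shift $\varphi$, of width $D$ say, lowers $\theta\rho$ by at least $1$. Sweep a sphere of dimension less than $m$ in $\{\theta\rho\le r\}$ to a sphere $z$ in $X^{(m)}$, and fill $z$ by a disk $w$ in $X^{(m)}$. For large $j$, the disk $\varphi^jw$ together with the geodesic homotopies between $z,\varphi z,\dots,\varphi^jz$ fills $z$ inside $\{\theta\rho\le r+(D+1)|\theta|\}$.
\end{proof}

\end{document}
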